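\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{defin}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Fourier series with an integrable majorant]{Divergent Fourier series with an integrable majorant of partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Fourier series is constructed that diverges almost everywhere although all its partial sums are dominated by one integrable function. Moreover, the majorant can be placed in $L(\log\log\log L)^{\beta}$ for every $\beta<1/2$. The triple logarithm is the right scale: a Fourier series whose partial sums have a majorant in $L\log\log\log L$ is shown to converge almost everywhere.
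\end{abstract}
\maketitle

\section{Introduction}

The pointwise theory of Fourier series revolves around the majorant $S^*f=\sup_N|S_Nf|$ of the partial sums. Convergence is proved by estimating this function, and divergence is usually obtained by making it infinite. For an individual series, however, a finite majorant does not guarantee convergence. Marcinkiewicz \cite{M} modified Kolmogorov's example \cite{Ko} so that the series still diverges a.e., while $S^*f<\infty$ a.e.; see also \cite[Chapter VIII]{Z} and the survey \cite{U}. This leaves the problem of how small the majorant of a divergent series can be. In the first place, \emph{must a Fourier series converge almost everywhere if its partial sums have an integrable majorant?}

The positive information known to us comes from the inequality $|f|\le S^*f$. Thus, it suffices that $S^*f\in L^p$ with $p>1$ (Carleson \cite{C}, Hunt \cite{H}), or that $S^*f\in L\log L\log\log\log L$ (Antonov \cite{A1}); the recent preprint \cite{O}, which we do not use, lowers this to $L\log L$. No argument based on the size of $f$ alone can reach $L^1$. Indeed, Kheladze \cite{Kh} showed that every nonnegative integrable function is the modulus of some $f$ with $S^*f\in L^1$. (For integrability of $S^*f$ under smoothness assumptions, see \cite{A2}.) On the negative side, the strongest refinements of Kolmogorov's example, such as \cite{Kon} and \cite{Ga}, have infinite majorant. We have found no answer to the above question in the literature.

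We show that the answer is negative, but only barely so. The majorant of an a.e.\ divergent series can be integrable, and even somewhat better than that, whereas a majorant in $L\log\log\log L$ forces convergence. In the convergence theorem, the triple logarithm is the price of summing weak type estimates, as it is in Antonov's theorem. The example shows that a loss on this scale cannot be avoided. The closest earlier phenomenon seems to be Lie's result \cite{Li} that an extra iterated logarithm is necessary in the convergence problem for lacunary partial sums.

The example is built by iteration. Each step places modulated copies of the previous polynomial in separate frequency blocks, one for each member of a partition of unity, so that a partial sum splits only one copy. This device is familiar from Men$'$shov-type correction theorems; see, e.g., \cite{KP}. The same blocks also carry a new term, which combines a Riesz product with a variant of Fefferman's example \cite{F}. It raises suitable partial sums by the maximal function of the Riesz product, at a much smaller cost in $L^1$. After many steps, the law of large numbers turns these increments into an almost constant oscillation.

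The results are stated in \S2. In \S3 we first construct the example, by elementary means, and then prove the convergence theorem with the help of the Lacey--Thiele lemmas \cite{LT}.

\section{Notation and precise statements}

We put $\T=\R/\Z$, $e(t)=e^{2\pi it}$, $e_n(x)=e(n\cdot x)$, and $S_Nf=\sum_{|n|\le N}\widehat f(n)e_n$. The Lebesgue measure of a set $E$ is $|E|$, its indicator function is $1_E$, and $\|t\|$ is the distance from $t$ to $\Z$. The letters $C,c$ stand for positive absolute constants. Finally,
\[
\ell(t)=\log\log\log(t+100),\qquad t\ge0.
\]

\begin{theorem}\label{div}
Let $\Theta\colon[0,\infty)\to[1,\infty)$ be nondecreasing, with $\Theta(t)=o(\sqrt{\ell(t)})$ as $t\to\infty$. There is a real function $f\in L^1(\T)$ whose Fourier series diverges almost everywhere and which satisfies
\[
\int_\T S^*f\cdot\Theta(S^*f)<\infty .
\]
In particular, $S^*f\in L^1(\T)$.
\end{theorem}

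\begin{remark}
The function $f$ is the real part of a function in $H^1$ whose Taylor sums have a majorant of the same class. The series converges in $L^1$, because its partial sums are dominated and converge in measure.
\end{remark}

\begin{theorem}\label{conv}
If $f\in L^1(\T)$ and $\int_\T S^*f\cdot\ell(S^*f)<\infty$, then $S_Nf\to f$ almost everywhere.
\end{theorem}

\begin{remark}
Thus, the condition $S^*f\in L(\log\log\log L)^\beta$ implies convergence a.e.\ for $\beta\ge1$ and does not imply it for $\beta<1/2$. We do not know what happens for $1/2\le\beta<1$.
\end{remark}

\section{Proofs}

\subsection{Partial sums in several variables}
We order $\Z^d$ lexicographically, the \emph{last} coordinate being the most significant. For a trigonometric polynomial $P$ on $\T^d$ and $N\in\Z^d$, put
\[
T_NP=e_{-N}\sum_{n\prec N}\widehat P(n)e_n,\qquad P^*=\sup_N|T_NP|.
\]
Clearly, $|P|\le P^*$. By $\deg P$ we mean the largest modulus of a coordinate of a frequency of $P$. If $P(x,y)=\sum_np_n(x)e_n(y)$ with $x\in\T^{d-1}$ and $y\in\T$, then
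\begin{equation}\label{split}
T_{(m,n)}P(x,y)=e_{-m}(x)\,T_n[P(x,\cdot)](y)+T_mp_n(x).
\end{equation}
Iterating \eqref{split} and using the logarithmic bound for the Lebesgue constants, we get
\begin{equation}\label{leb}
P^*\le Cd\,\|P\|_\infty\log(2+\deg P).
\end{equation}
For a product $P(x)=u_1(x_1)\cdots u_d(x_d)$, the same iteration gives
\begin{equation}\label{prod}
P^*(x)\le\sum_{k=1}^d\Big(\prod_{l<k}|u_l(x_l)|\Big)\,u_k^*(x_k)\,\prod_{l>k}\|\widehat{u_l}\|_\infty .
\end{equation}

The next lemma brings us back to the circle.

\begin{lemma}\label{transfer}
Let $\cP$ be a polynomial on $\T^d$ with $\deg\cP<H$, and let $\lambda\ge2H$ be an integer. Put $\gamma(u)=(u,\lambda u,\dots,\lambda^{d-1}u)$ and $P=\cP\circ\gamma$.
\begin{enumerate}
\item We have $\deg P<\lambda^d$, the nonzero coefficients of $P$ are those of $\cP$, and $P^*=\cP^*\circ\gamma$. Also, $T_{\lambda^{d-1}n}P=(T_{(0,n)}\cP)\circ\gamma$ for $|n|<H$.
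\item If $\Phi$ is $\lambda$-Lipschitz on $\T^d$ in the sup metric, then $|\int_\T\Phi\circ\gamma-\int_{\T^d}\Phi|\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $n\mapsto\sum_ln_l\lambda^{l-1}$ is strictly increasing on the box $\max_l|n_l|<H$, whence (1). Next, split $\T^d$ into cubes of side $1/\lambda$. The cube containing $\gamma(u)$ is determined by the first $d$ digits of $u$ in base $\lambda$, so all cubes are equally likely. This gives (2).
\end{proof}

\subsection{Two building blocks}
From now on, $r$ is a sufficiently large integer. Consider the Riesz products on $\T^r$,
\[
R_i(z)=\prod_{j\le i}(1+\cos2\pi z_j),\qquad R=R_r,
\]
and put $\rho=\max_{1\le i\le r}R_i$ and $\mu=\int\rho$. Then $0\le\rho\le2^r$ and
\begin{equation}\label{mu}
\mu\ge cr .
\end{equation}
This is the usual reverse maximal inequality for martingales. Indeed, if $a\ge1$, the first $R_i$ that exceeds $a$ is at most $2a$, so $\int_{\{\rho>a\}}R\le2a|\{\rho>a\}|$. Dividing by $2a$ and integrating in $a$, we obtain
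\[
\mu\ge\frac12\int R\log R=\frac r2\int_\T(1+\cos2\pi t)\log(1+\cos2\pi t)\,dt,
\]
and the last integral is positive by Jensen's inequality.

The second block is a smoothed sawtooth. Let $D\ge\exp5^r$ be an integer. Put
\[
a_m=\Big(1-\frac m{D^2}\Big)_+-\Big(1-\frac mD\Big)_+,\qquad
\psi=\sum_{m\ge1}\frac{a_m}m(e_{-m}-e_m),\qquad L=\sum_{m\ge1}\frac{a_m}m .
\]
Then $0\le a_m\le\min(1,m/D)$ and $|L-\log D|\le1$; in particular, $L\ge4^r$. Moreover, $\psi(0)=0$, and $\psi'$ is $-2\pi i$ times the difference of two Fej\'er kernels. Therefore,
\begin{equation}\label{psi}
\int\psi=0,\quad \|\psi\|_\infty\le\|\psi'\|_1\le4\pi,\quad \|\widehat\psi\|_\infty\le\frac1D,\quad \psi^*\le2L .
\end{equation}
Since $T_0\psi=\sum_{m\ge1}a_me_{-m}/m$, we also have
\begin{equation}\label{peak}
|T_0\psi(t)-L|\le2\pi\qquad\text{if }\|t\|\le D^{-2}.
\end{equation}

We combine the two blocks on $\T^{2r}$, with the variables listed in the order $x=(z_1,t_1,\dots,z_r,t_r)$. For $1\le i\le r$ and $\theta\in\T$, let
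\[
h_{i,\theta}(x)=L^{-1}R(z)\,\psi(t_i-\theta).
\]

\begin{lemma}\label{block}
We have $h_{i,\theta}^*\le2R_i+C$ everywhere, and $\Re T_0h_{i,\theta}\ge R_i-C$ whenever $\|t_i-\theta\|\le D^{-2}$.
\end{lemma}
\begin{proof}
Apply \eqref{prod} to $Lh_{i,\theta}$. The term corresponding to the variable $t_i$ is at most $2LR_i$, and the other terms add up to at most $Cr2^r\le CL$. This proves the first claim. Next, sort the negative frequencies by their last nonzero coordinate. Since $\widehat\psi(0)=0$, we obtain
\[
L\,T_0h_{i,\theta}=R_i\,(T_0\psi)(t_i-\theta)+\frac12\,\psi(t_i-\theta)\sum_{j>i}R_{j-1}\,e(-z_j).
\]
It remains to use \eqref{peak} and the inequality $2^r\le L$.
\end{proof}

\subsection{Inductive construction}
Let $Q$ be a polynomial on $\T$ and $D$ an integer. We call the pair $(Q,D)$ \emph{admissible} if
\[
D\ge\exp5^r,\qquad \deg Q<D,\qquad \|\widehat Q\|_\infty\le(\log D)^{-2}.
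\]
For such a pair we put $Q^+=\max_{|N|<D}\Re T_NQ$. Note that $Q^+\le Q^*\le2D$.

\begin{lemma}\label{step}
For every admissible pair $(Q,D)$ there is an admissible pair $(P,D')$ such that $D'\le D^{90r^2}$ and
\begin{itemize}
\item[(i)] $\|P\|_1\le\|Q\|_1+C\sqrt r$;
\item[(ii)] $\int P^+\ge\int Q^++\mu-C\sqrt r$;
\item[(iii)] $\int(P^*-a)_+\le\iint(Q^*(y)+2\rho(z)-a)_+\,dy\,dz+C\sqrt r$ for all $a\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $K=D^3$ and $M=2DK$. We first construct a polynomial $\cP=B+\widetilde Q$ in the variables $(x,y)\in\T^{2r}\times\T$, with $y$-frequencies in $[0,rM)$.

\emph{The new term.} Define
\[
B(x,y)=\sum_{i=1}^r\sum_{j=0}^{M-1}h_{i,j/M}(x)\,e_{(i-1)M+j}(y),\qquad W(x,y)=[B(x,\cdot)]^*(y).
\]
We claim that
\begin{equation}\label{W}
\int W\le C\sqrt r .
\end{equation}
Let $\beta(t,y)=\sum_{j=0}^{M-1}\psi(t-j/M)e_j(y)$ and $\Delta(y)=\min(M,\|y\|^{-1})$. By \eqref{psi} and summation by parts, $\beta(t,\cdot)$ and all its partial sums are bounded by $C\Delta$. Hence
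\[
W\le\frac RL\Big(\max_{i\le r}\Big|\sum_{l\le i}e_{(l-1)M}(y)\,\beta(t_l,y)\Big|+C\Delta(y)\Big).
\]
For $y$ fixed, the summands are independent functions of $t_1,\dots,t_r$ with zero mean. By Doob's $L^2$ inequality, the integral of the maximum over these variables is at most $C\sqrt r\,\Delta(y)$. Since $\int R=1$ and $\int\Delta\le C\log M\le CL$, we get \eqref{W}.

\emph{A partition of unity.} Split $\T^{2r}$ into cubes of side $1/K$. To each cube we assign a label $\nu=(i,k)$. Here $i$ is an index for which $R_i=\rho$ at the center of the cube, and $k\in\{0,\dots,K-1\}$ is such that $t_i\in[k/K,(k+1)/K)$ on the cube. Let $X_\nu$ be the union of the cubes labeled $\nu$, and let $\nu(x)$ be the label at $x$. Then $|X_\nu|\le1/K$, and $R_i\ge\rho-Cr2^r/K\ge\rho-1$ on $X_\nu$.

Let $\chi_\nu$ be the convolution of $1_{X_\nu}$ with the product of $2r$ Fej\'er kernels of degree $K^2-1$. Then
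\[
\chi_\nu\ge0,\qquad\sum_\nu\chi_\nu=1,\qquad\|\widehat{\chi_\nu}\|_\infty\le1/K.
\]
Put $\kappa(x)=1-\chi_{\nu(x)}(x)$. The set of $x$ with $\nu(x-v)\ne\nu(x)$ has measure at most $K\sum_l\|v_l\|$. The integral of $\|v_l\|$ against the Fej\'er kernel is at most $CK^{-2}\log K$. Thus,
\begin{equation}\label{kappa}
\int\kappa\le CrK^{-1}\log K\le D^{-2}.
\end{equation}
Also, by \eqref{leb} and admissibility,
\begin{equation}\label{cross}
\|\widehat Q\|_\infty\,\chi_\nu^*\le Cr/\log D\le1 .
\end{equation}

\emph{The copies of $Q$.} For $\nu=(i,k)$, put $N_\nu=(i-1)M+2Dk+D$. The intervals $(N_\nu-D,N_\nu+D)$ are disjoint. Define
\[
\widetilde Q(x,y)=\sum_\nu\chi_\nu(x)\,e_{N_\nu}(y)\,Q(y).
\]
A partial sum in $y$ splits at most one term of this sum. Therefore, $[\widetilde Q(x,\cdot)]^*\le Q^*$, and
\begin{equation}\label{copy}
\Re T_{N_\nu+N}[\widetilde Q(x,\cdot)]\ge\Re T_NQ-2\kappa(x)Q^*\qquad(x\in X_\nu,\ |N|<D).
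\end{equation}

\emph{Estimates for $\cP=B+\widetilde Q$.} The coefficient of $e_n(y)$ in $\cP$, for $n=(i-1)M+j$, is the sum of $h_{i,j/M}$ and at most one term $\widehat Q(n-N_\nu)\chi_\nu$. So \eqref{split}, Lemma \ref{block}, and \eqref{cross} give
\begin{equation}\label{upper}
|\cP|\le|Q(y)|+W,\qquad \cP^*\le Q^*(y)+2\rho(z)+W+C .
\end{equation}
Now let $x\in X_\nu$, $\nu=(i,k)$. Choose $|N|<D$ with $\Re T_NQ(y)=Q^+(y)$, and take $n=N_\nu+N$. Then $n=(i-1)M+j$, where both $j/M$ and $t_i$ lie in $[k/K,(k+1)/K)$. We apply \eqref{split} with $m=0$, and then Lemma \ref{block}, \eqref{cross}, and \eqref{copy}. This yields
\begin{equation}\label{lower}
\max_{0\le n<rM}\Re T_{(0,n)}\cP\ge Q^+(y)+\rho(z)-W-2\kappa(x)Q^*(y)-C .
\end{equation}
By \eqref{kappa}, the term $2\kappa Q^*$ has integral at most $4/D$.

\emph{Return to the circle.} We have $\deg\cP<D^6$ and $\|\widehat\cP\|_\infty\le(LD)^{-1}+K^{-1}\le1/D$. In particular, $\cP$ has at most $D^{21r}$ nonzero coefficients. Hence $|\cP|$, $\cP^*$, and the left-hand side of \eqref{lower} are $\lambda$-Lipschitz with $\lambda=D^{30r}$. Apply Lemma \ref{transfer} with this $\lambda$ and $H=D^6$, and put $P=\cP\circ\gamma$ and $D'=\lambda^{2r+1}$. Then $D'\le D^{90r^2}$. The pair $(P,D')$ is admissible because $1/D\le(90r^2\log D)^{-2}$. Finally, (i)--(iii) follow by integration of \eqref{upper} and \eqref{lower}, in view of \eqref{W} and Lemma \ref{transfer}.
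\end{proof}

\subsection{Divergence}
Starting with $Q=0$ and $D=\lceil\exp5^r\rceil$, we apply Lemma \ref{step} $s=4^r$ times. Let $(P,D_s)$ be the resulting pair. By (i) and (ii),
\[
\|P\|_1\le Cs\sqrt r,\qquad \int P^*\ge s\mu-Cs\sqrt r .
\]
Let $\rho_1,\dots,\rho_s$ be independent copies of $\rho$. Induction on the basis of (iii) shows that
\[
\int(P^*-2s\mu)_+\le2\,\mathbb E\Big|\sum_{j=1}^s(\rho_j-\mu)\Big|+Cs\sqrt r\le2\sqrt s\,2^r+Cs\sqrt r\le Cs\sqrt r .
\]
Also, $\log D_s\le(90r^2)^s(5^r+1)$, whence $P^*\le2D_s\le\exp\exp5^r$ for large $r$.

Put $V_r=P/(s\mu)$ and $w_r=|V_r|+(V_r^*-2)_+$. By \eqref{mu},
\begin{equation}\label{V}
\|w_r\|_1\le Cr^{-1/2},\qquad \|w_r\|_\infty\le2\exp\exp5^r,\qquad |\{V_r^*>1/2\}|\ge1/4 .
\end{equation}
The last inequality holds for large $r$ because
\[
1-Cr^{-1/2}\le\int V_r^*\le\frac12+\frac32|\{V_r^*>1/2\}|+\|w_r\|_1.
\]

\begin{proof}[Proof of Theorem \ref{div}]
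Let $\Phi(t)=t\Theta(t)$. For $k$ fixed, \eqref{V} and the assumption on $\Theta$ show that
\[
\int\Phi(2^{k+1}w_r)\le C2^kr^{-1/2}\,\Theta(2^{k+2}\exp\exp5^r)\to0\qquad(r\to\infty).
\]
For every $k\ge1$, choose $r_k$ so large that \eqref{V} holds and this integral is at most $2^{-k}$. Next, choose integers $n_k$ so that the spectra of the polynomials $e_{n_k}V_{r_k}$ are positive and follow one another. For $\tau_k,\theta_k\in\T$, put
\[
f(x)=\Re\sum_{k\ge1}e(\theta_k)\,e_{n_k}(x)\,V_{r_k}(x-\tau_k),\qquad g(x)=\sum_{k\ge1}w_{r_k}(x-\tau_k).
\]
Both series converge in $L^1$. A partial sum of the Fourier series of $f$ splits at most one block, so $S^*f\le2+g$. At any point where $g(x)<\infty$, there is $k$ with $w_{r_k}(x-\tau_k)\ge2^{-k}g(x)$. Consequently,
\[
\int\Phi(S^*f)\le\Phi(4)+\sum_k\int\Phi(2^{k+1}w_{r_k})<\infty .
\]

It remains to choose the parameters. Let all $\tau_k$ and $\theta_k$ be independent and uniformly distributed, and fix $x$. With probability at least $1/4$, some partial sum of the $k$th block has modulus greater than $1/2$ at $x$; this event depends only on $\tau_k$. Given this, the real part of that sum has modulus at least $1/4$ with probability at least $2/3$. By the Borel--Cantelli lemma, this happens almost surely for infinitely many $k$, and then $S_Nf(x)$ is not a Cauchy sequence. By Fubini's theorem, almost every choice of the parameters gives divergence a.e.
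\end{proof}

\subsection{A modulation invariant maximal function}
We turn to Theorem \ref{conv} and pass to the real line. A \emph{bump} on a bounded open interval $I$ is a function $\chi\in C_c^\infty(I)$ with $|\chi^{(k)}|\le|I|^{-k}$ for $0\le k\le3$. For $u\in L^1(\R)$, put
\[
\cN u(x)=\sup|I|^{-1}\,|\widehat{\chi u}(\xi)|,
\]
where the supremum is over all $I\ni x$, all bumps $\chi$ on $I$, and all $\xi\in\R$. This function is lower semicontinuous, and $|u|\le C\cN u$ a.e. The uncentered Hardy--Littlewood operator is denoted by $\cM$.

Let $f$ be as in Theorem \ref{conv}. Fix $\eta\in C_c^\infty(-1/4,1/4)$ equal to $1$ on $[-1/8,1/8]$, and put $u=\eta f$ and $\Omega_t=\{\cN u>t\}$.

\begin{lemma}\label{grand}
There is $t_0$ such that $\Omega_{t_0}\subset[-1,1]$ and $\int_{t_0}^\infty|\Omega_t|\,\ell(t)\,dt<\infty$.
\end{lemma}
\begin{proof}
We adapt the standard argument for the grand maximal function in the theory of Hardy spaces. Put $g=S^*f$ and $G=(\cM\cM g^{1/2})^2$. We use Peetre's inequality (see \cite[\S2.2]{G}): if $v$ is bounded and has spectrum in $[-a,a]$, then
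\begin{equation}\label{peetre}
|v(x-y)|\le C(1+a|y|)^2\big(\cM|v|^{1/2}(x)\big)^2 .
\end{equation}
Fix a real even Schwartz function $\phi$ with $\widehat\phi=1$ on $[-1/2,1/2]$ and $\widehat\phi=0$ off $[-1,1]$. For $a>0$, put $\phi_a=a\phi(a\,\cdot)$ and $v_\xi=(e_\xi\phi_a)*f$.

We claim that $|v_\xi|\le C(\cM g^{1/2})^2$. If $|\xi|\le4a$, then $v_\xi=(e_\xi\phi_a)*S_{\lfloor5a\rfloor}f$, and it suffices to apply \eqref{peetre} to $S_{\lfloor5a\rfloor}f$. If $|\xi|>4a$, consider $v=v_\xi+v_{-\xi}$. It is obtained from $f$ by an even multiplier of uniformly bounded variation, so $|v|\le Cg$ by summation by parts. The spectrum of $v$ lies in $[-2|\xi|,2|\xi|]$, and $v_\xi=(e_\xi\phi_{|\xi|})*v$. Thus \eqref{peetre} again proves the claim.

One more application of \eqref{peetre}, now to $e_{-\xi}v_\xi=\phi_a*(e_{-\xi}f)$, gives
\begin{equation}\label{tang}
|\phi_a*(e_{-\xi}f)(y)|\le C(1+a|x-y|)^2G(x)\qquad(a>0,\ \xi,x,y\in\R).
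\end{equation}
Let $\chi$ be a bump on $I\ni x$, and let $\lambda_l=2^l/|I|$. Write $\chi=\sum_{l\ge0}\chi_l$, where $\chi_0=\chi*\phi_{\lambda_0}$ and $\chi_l=\chi*(\phi_{\lambda_l}-\phi_{\lambda_{l-1}})$ for $l\ge1$. By Taylor's formula and the decay of $\phi$,
\[
|\chi_l(y)|\le C2^{-3l}(1+|x-y|/|I|)^{-4}.
\]
Since $\chi_l=\chi_l*\phi_{2\lambda_l}$, inequality \eqref{tang} yields $|\int\chi_le_{-\xi}f|\le C2^{-l}|I|G(x)$. Therefore, $|\widehat{\chi f}(\xi)|\le C|I|G(x)$.

If $|I|\le1/2$ and $\chi$ is a bump on $I$, then $\chi\eta$ is a bounded multiple of a bump. Longer intervals contribute at most $C\|f\|_1$ to $\cN u$. Hence $\cN u\le CG+C\|f\|_1$ everywhere, and $\cN u\le C\|f\|_1$ off $[-1,1]$. Finally, $\cM\cM$ is bounded on $L^{3/2}(\T)$ and does not increase the $L^\infty$-norm, so
\[
|\{x\in\T\colon G(x)>t\}|\le Ct^{-3/4}\int_{\{g>t/4\}}g^{3/4}.
\]
We multiply this by $\ell(t)$, integrate in $t$, and use the assumption $\int g\,\ell(g)<\infty$.
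\end{proof}

The information carried by $\cN$ will be used in the following form.

\begin{defin}[Functions of type $(\alpha,\Omega)$]
Let $\Omega\subset\R$ be bounded and open, and let $d(x)=\dist(x,\Omega^c)$. A function $b\in L^1(\R)$ is of type $(\alpha,\Omega)$ if it vanishes off $\Omega$ and, for all $\xi\in\R$ and $\Psi\in C^\infty(\R)$,
\begin{equation}\label{type}
\Big|\int b\,e_{-\xi}\Psi\Big|\le\alpha\int_\Omega\big(|\Psi|+d|\Psi'|+d^2|\Psi''|\big).
\end{equation}
\end{defin}

\begin{lemma}\label{whitney}
\begin{enumerate}
\item If $v\in L^1(\R)$ and $\cN v\le\alpha$ off $\Omega$, then $v1_\Omega$ is of type $(C\alpha,\Omega)$.
\item If $b$ is of type $(\alpha,\Omega)$, then $\cN b\le3\alpha\,\cM1_\Omega$ off $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a smooth Whitney partition $1_\Omega=\sum_j\chi_j$. Here $\chi_j$ is a bounded multiple of a bump on $I_j$, the intervals $3I_j$ have bounded overlap, and $d$ is comparable to $|I_j|$ on $3I_j$. A fixed dilate of $I_j$ meets $\Omega^c$, so $\|\widehat{\chi_jv}\|_\infty\le C\alpha|I_j|$. Let $\Psi_j$ be the product of $\Psi$ and a standard cutoff equal to $1$ on $I_j$ and supported in $3I_j$. Then
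\[
\Big|\int\chi_jv\,e_{-\xi}\Psi\Big|\le\|\widehat{\chi_jv}\|_\infty\|\widehat{\Psi_j}\|_1\le C\alpha\big(\|\Psi_j\|_1+|I_j|^2\|\Psi_j''\|_1\big).
\]
It remains to sum over $j$.

(2) If $I$ meets $\Omega^c$, then $d\le|I|$ on $I$. So \eqref{type} gives $|\widehat{\chi b}(\xi)|\le3\alpha|I\cap\Omega|$ for every bump $\chi$ on $I$.
\end{proof}

\subsection{An estimate for the Carleson operator}
Let $\Pi_\xi$ be the Fourier projection onto $(-\infty,\xi]$, and let $\cC b=\sup_{\xi\in\mathbb Q}|\Pi_\xi b|$. We recall two facts from \cite{LT}; see also \cite[\S\S2--3]{L}.

A \emph{tile} is a product $p=I_p\times\omega_p$ of dyadic intervals with $|I_p||\omega_p|=1$. The lower and upper halves of $\omega_p$ are $\omega_p^-$ and $\omega_p^+$, and $c(I)$ is the center of $I$. For a suitable fixed Schwartz function $\varphi$ with spectrum in $[-1/8,1/8]$, put
\[
\varphi_p(x)=|I_p|^{-1/2}e\big(c(\omega_p^-)x\big)\,\varphi\Big(\frac{x-c(I_p)}{|I_p|}\Big),\qquad
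A_\xi b=\sum_{p\colon\xi\in\omega_p^+}\langle b,\varphi_p\rangle\varphi_p .
\]
A \emph{tree} with top tile $I_T\times\omega_T$ is a set $T$ of tiles with $I_p\subset I_T$ and $\omega_p\supset\omega_T$. It is a \emph{$+$tree} if $\omega_T\subset\omega_p^+$ for all $p\in T$ other than the top. For $b\in L^2(\R)$ and a finite set $\mathbf S$ of tiles, $\size\mathbf S$ is the supremum of $(|I_T|^{-1}\sum_{p\in T}|\langle b,\varphi_p\rangle|^2)^{1/2}$ over all $+$trees $T\subset\mathbf S$.

\begin{enumerate}
\item[F1.] The operators $A_\xi$ are uniformly bounded on $L^2$. Up to a constant factor, $\Pi_\xi$ is a weak limit of averages of the operators $U^{-1}A_{\xi'}U$. Here $U$ is a unitary composition of a translation, a modulation, and a dilation, $\xi'$ depends on $\xi$ and $U$, and the averaging over $U$ does not depend on $\xi$.
\item[F2.] (The density, size, and tree lemmas combined.) Let $N\colon\R\to\R$ be measurable, $|E|\le\tau$, and $E_p=E\cap N^{-1}(\omega_p^+)$. Then $\mathbf S$ splits into sets $\mathbf S_n$, $n\in\Z$, where $\mathbf S_n$ is a union of trees $T$ with $\sum|I_T|\le C4^{-n}\tau$. Each of these trees satisfies
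\[
\sum_{p\in T}|\langle b,\varphi_p\rangle\langle\varphi_p,1_{E_p}\rangle|\le C|I_T|\min\big(\size\mathbf S,\,2^n\tau^{-1/2}\|b\|_2\big)\min(1,4^n).
\]
\end{enumerate}
Summing over $n$ in F2, we see that if $\size\mathbf S\le C\alpha$, then
\begin{equation}\label{tiles}
\sum_{p\in\mathbf S}|\langle b,\varphi_p\rangle\langle\varphi_p,1_{E_p}\rangle|\le C\alpha\tau\log\Big(2+\frac{\|b\|_2^2}{\alpha^2\tau}\Big).
\end{equation}

\begin{lemma}\label{carl}
Let $b\in L^2(\R)$ be of type $(\alpha,\Omega)$, let $F\subset\Omega^c$, and let $|F|,|\Omega|\le\tau$. Then
\[
\int_F\cC b\le C\alpha\tau\log\Big(2+\frac{\|b\|_2^2}{\alpha^2\tau}\Big).
\]
\end{lemma}
\begin{proof}
It suffices to estimate $|\int_E\Pi_{N(x)}b(x)\,dx|$ for all $E\subset F$ and all measurable $N$ with finitely many values. The statement is invariant under translations, modulations, and dilations. So, by F1, it suffices to prove \eqref{tiles} for an arbitrary finite set $\mathbf S$.

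Put $w_I(x)=(1+|x-c(I)|/|I|)^{-1}$ and $\delta_I=\dist(I,\Omega^c)/|I|$. Then
\begin{equation}\label{decay}
d\le(1+\delta_I)\frac{|I|}{w_I},\qquad
|(e_{-\xi}\varphi_p)^{(k)}|\le C|I_p|^{-k-1/2}w_{I_p}^{12}\quad(\xi\in\omega_p,\ k\le2).
\end{equation}

\emph{Tiles with $\delta_{I_p}\ge1$.} Fix a dyadic interval $I$ with $\delta_I\ge1$. If $I_p=I$, then \eqref{type} and \eqref{decay} give $|\langle b,\varphi_p\rangle|\le C\alpha\delta_I^2|I|^{1/2}$. The sets $E_p$ with $I_p=I$ are disjoint subsets of $\Omega^c$, so
\[
\sum_{I_p=I}|\langle\varphi_p,1_{E_p}\rangle|\le C|I|^{-1/2}\int_{\Omega^c}w_I^{12}\le C\delta_I^{-11}|I|^{1/2}.
\]
The total contribution of these tiles is at most $C\alpha\sum_I|I|\delta_I^{-9}$. If $x$ lies in such an interval $I$, then $|I|\le d(x)\le2\delta_I|I|$. Hence $\sum_{I\ni x}\delta_I^{-9}\le C1_\Omega(x)$, and the contribution is at most $C\alpha|\Omega|$.

\emph{Tiles with $\delta_{I_p}<1$.} We show that their size is at most $C\alpha$; then \eqref{tiles} applies to them. Let $T$ be a $+$tree of such tiles, let $\xi\in\omega_T$, and let $H=\sum_{p\in T}a_p\varphi_p$ with $\sum|a_p|^2=1$. We must prove that $|\langle b,H\rangle|\le C\alpha|I_T|^{1/2}$. For this, we apply \eqref{type} to $\Psi=e_\xi\overline H$.

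Wave packets of different scales in a $+$tree have disjoint spectra, and those of the same scale are almost orthogonal. So $\|H\|_2\le C$, and
\[
\int|\Psi|\le C|I_T|^{1/2}+C\sum_{p\in T}|I_p|^{-1/2}\int_{\R\setminus3I_T}w_{I_p}^{12}\le C|I_T|^{1/2}.
\]
Next, put $\vartheta_p=\min(d/|I_p|,|I_p|/d)$. By \eqref{decay}, for $k=1,2$ we have
\[
d^k|\Psi^{(k)}|\le C\sum_{p\in T}|a_p|\,|I_p|^{-1/2}\vartheta_pw_{I_p}^9 .
\]
Applying the Cauchy--Schwarz inequality first in $x$ and then in $p$, we get
\[
\int d^k|\Psi^{(k)}|\le C\Big(\int\sum_{p\in T}\vartheta_p^2w_{I_p}^4\Big)^{1/2}\le C\Big(\int w_{I_T}^2\Big)^{1/2}\le C|I_T|^{1/2}.
\]
Here we have used two observations. The sum of $w_{I_p}^4$ over the tiles of $T$ of one scale is at most $Cw_{I_T}^2$. Also, $\vartheta_p$ depends on $p$ only through the scale, and the sum of its squares over all dyadic scales is bounded.
\end{proof}

\subsection{Convergence}
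We prove Theorem \ref{conv}, keeping the notation of Lemma \ref{grand}. For every large integer $s$, say $s\ge s_0$, choose $t_s$ in $J_s=[2^{2^s},2^{2^{s+1}}]$ so that
\[
m_s:=t_s|\Omega_{t_s}|\le\frac1{2^s\log2}\int_{J_s}|\Omega_t|\,dt .
\]
This is possible because $\int_{J_s}dt/t=2^s\log2$. Put $\varepsilon_s=m_s+m_{s+1}+4^{-s}$. Since $\ell(t)\ge c\log s$ on $J_s$, Lemma \ref{grand} shows that
\begin{equation}\label{sum}
\sum_s2^s\varepsilon_s\log s<\infty .
\end{equation}
Let $u_s=u1_{\Omega_{t_s}}$ and $b_s=u_s-u_{s+1}$. Then $u=(u-u_{s_0})+\sum_{s\ge s_0}b_s$ in $L^1$. The function $u-u_{s_0}$ is bounded, and $|b_s|\le Ct_{s+1}$.

Fix $\tau\in[s^{-2},1]$, and put
\[
h=t_s1_{\Omega_{t_s}}+t_{s+1}1_{\Omega_{t_{s+1}}},\qquad\alpha=2\varepsilon_s/\tau,\qquad\Omega=\{\cM h>\alpha\}.
\]
Then $|\Omega|\le2\|h\|_1/\alpha\le\tau$. If $s_0$ is large enough, we have $\alpha<t_s$, whence $\Omega\supset\Omega_{t_s}$. By Lemma \ref{whitney}(1), $u_s$ is of type $(Ct_s,\Omega_{t_s})$, and similarly for $u_{s+1}$. By Lemma \ref{whitney}(2), $\cN b_s\le C\cM h\le C\alpha$ off $\Omega$. Using Lemma \ref{whitney}(1) once more, we conclude that $b_s$ is of type $(C\alpha,\Omega)$.

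We have $\|b_s\|_2^2/(\alpha^2\tau)\le C16^st_{s+1}^2$, so the logarithm in Lemma \ref{carl} is at most $C2^s$. Thus, $\int_F\cC b_s\le C2^s\varepsilon_s$ whenever $F\subset\Omega^c$ and $|F|\le\tau$. It follows that
\[
|\{\cC b_s>C2^s\varepsilon_s/\tau\}|\le2\tau,\qquad s^{-2}\le\tau\le1 .
\]
We sum these estimates in the manner of Stein and Weiss \cite{SW}. Remove from $[-1,1]$ a set $Z_s$ of measure $2s^{-2}$ on which $\cC b_s$ is largest. Integrating the decreasing rearrangement, we obtain
\[
\int_{[-1,1]\setminus Z_s}\cC b_s\le C2^s\varepsilon_s\log s .
\]
Almost every point lies in only finitely many sets $Z_s$. Hence, by \eqref{sum}, $\sum_s\cC b_s<\infty$ a.e.\ on $[-1,1]$.

By Carleson's theorem, the partial Fourier integrals of $u-u_{s_0}$ and of each $b_s$ converge a.e.\ to these functions. Those of $b_s$ are dominated by $2\cC b_s$, so we may pass to the limit term by term. This gives
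\[
\int_{-N}^N\widehat u(\xi)e(\xi x)\,d\xi\to u(x)\qquad\text{for a.e. }x\in[-1,1]
\]
as $N\to\infty$ through the integers. For $|x|<1/8$, the difference between this integral and $S_Nf(x)$ tends to zero by the Riemann--Lebesgue lemma. So $S_Nf\to f$ a.e.\ on $(-1/8,1/8)$. Applying this to translates of $f$, we finish the proof. \qed

\begin{thebibliography}{99}

\bibitem{A1} N. Yu. Antonov, \emph{Convergence of Fourier series}, East J. Approx. \textbf{2} (1996), 187--196.

\bibitem{A2} N. Yu. Antonov, \emph{Integrability of the majorants of Fourier series and divergence of the Fourier series of functions with restrictions on the integral modulus of continuity}, Math. Notes \textbf{76} (2004), 606--619.

\bibitem{C} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. \textbf{116} (1966), 135--157.

\bibitem{F} C. Fefferman, \emph{On the divergence of multiple Fourier series}, Bull. Amer. Math. Soc. \textbf{77} (1971), 191--195.

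\bibitem{Ga} M. R. Gabdullin, \emph{Further results on everywhere divergent Fourier series}, arXiv:2612.06220.

\bibitem{G} L. Grafakos, \emph{Modern Fourier analysis}, 3rd ed., Springer, 2014.

\bibitem{H} R. A. Hunt, \emph{On the convergence of Fourier series}, Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235--255.

\bibitem{Kh} Sh. V. Kheladze, \emph{Convergence of Fourier series almost everywhere and in the $L$-metric}, Math. USSR-Sb. \textbf{35} (1979), 527--539.

\bibitem{KP} S. V. Kislyakov and P. S. Perstneva, \emph{Indicator functions with uniformly bounded Fourier sums and large gaps in the spectrum}, arXiv:2006.02561.

\bibitem{Ko} A. Kolmogoroff, \emph{Une s\'erie de Fourier--Lebesgue divergente presque partout}, Fund. Math. \textbf{4} (1923), 324--328.

\bibitem{Kon} S. V. Konyagin, \emph{On everywhere divergence of trigonometric Fourier series}, Sb. Math. \textbf{191} (2000), 97--120.

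\bibitem{L} M. T. Lacey, \emph{Carleson's theorem: proof, complements, variations}, arXiv:math/0307008.

\bibitem{LT} M. Lacey and C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. \textbf{7} (2000), 361--370.

\bibitem{Li} V. Lie, \emph{Pointwise convergence of Fourier series (I). On a conjecture of Konyagin}, J. Eur. Math. Soc. \textbf{19} (2017), 1655--1728.

\bibitem{M} J. Marcinkiewicz, \emph{Sur les s\'eries de Fourier}, Fund. Math. \textbf{27} (1936), 38--69.

\bibitem{O} OpenAI, \emph{Almost-everywhere Fourier convergence in $L\log L$}, preprint, 2026, github.com/openai/math.

\bibitem{SW} E. M. Stein and N. J. Weiss, \emph{On the convergence of Poisson integrals}, Trans. Amer. Math. Soc. \textbf{140} (1969), 35--54.

\bibitem{U} P. L. Ul'yanov, \emph{Kolmogorov and divergent Fourier series}, Russian Math. Surveys \textbf{38} (1983), no.~4, 57--100.

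\bibitem{Z} A. Zygmund, \emph{Trigonometric series}, vol.~I, 2nd ed., Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
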